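\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{atheorem}[subsection]{Theorem}
\newtheorem{adefinition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{aremark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sG}{\mathsf G}
\newcommand{\sP}{\mathsf P}
\newcommand{\Fl}{\mathscr F\!\ell}
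\newcommand{\Spl}{\mathrm{Spl}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}

\begin{document}
\title[Arthur's $SL_2$ and torsion classes]{Arthur's $SL_2$ and the torsion cohomology of compact unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the degrees in which a system of Hecke eigenvalues occurs in the mod $\ell$ cohomology of a compact unitary Shimura variety, of any signature and level, in terms of its global Galois representation. For a unitary group in $n$ variables and a prime $\ell>n$ unramified in the CM field, the bound is exactly the one that Arthur's conjectures give in characteristic $0$. In particular, the localized cohomology lies in the middle degree and is torsion-free unless the Galois representation has a summand $\sigma\oplus\sigma(1)$. Slightly weaker bounds hold for every $\ell$.
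\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S_K$ be a compact Shimura variety of dimension $d$. Its complex cohomology is built from automorphic representations, and Arthur's conjectures, \cite{Art89}, say how far from degree $d$ each of them can contribute. The parameter of an automorphic representation involves a copy of $SL_2$, which acts on cohomology as the Lefschetz $SL_2$. It can be read off from the Galois representation, where it produces strings of cyclotomic twists.

With coefficients in $\F_\ell$ there is still a Galois representation, and one can ask whether it controls the degrees in the same way. Caraiani and Scholze, \cite[Theorem 1.1]{CS17}, proved for compact unitary Shimura varieties that only degree $d$ occurs if the Galois representation is decomposed generic at all places above some completely split prime. The purpose of this paper is to remove the auxiliary prime, and to prove the whole of Arthur's bound.

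Let $F=F^+\mathcal K$ be a CM field containing an imaginary quadratic field $\mathcal K$. Let $G/\Q$ be a unitary similitude group in $n$ variables, attached either to a division algebra over $F$ with an involution of the second kind, or to an anisotropic hermitian space over $F$. Write $(p_\tau,q_\tau)$ for its signatures, where $\tau$ runs over the complex embeddings of $F$ extending a fixed one of $\mathcal K$, and let $\Sigma$ be the set of $\tau$ with $p_\tau q_\tau\neq0$. Thus $d=\sum_\tau p_\tau q_\tau$; we assume $d>0$. The level $K\subset G(\mathbb A_f)$ is neat, and otherwise arbitrary. A system $\m$ of Hecke eigenvalues in $H^i(S_K,\F_\ell)$ has a semisimple Galois representation $\rho_\m:G_F\to GL_n(\bar\F_\ell)$, by \cite{Sch15} or \cite{CS17}, cf.~Section~\ref{galois}. Let $\omega$ be the mod $\ell$ cyclotomic character.

\begin{adefinition}
For $\sigma$ irreducible, put $\sigma[m]=\sigma\oplus\sigma\omega\oplus\dots\oplus\sigma\omega^{m-1}$. The \emph{type} of a decomposition $\rho=\bigoplus_s\sigma_s[m_s]$ is the partition of $n$ which has $\dim\sigma_s$ parts equal to $m_s$ for each $s$. The \emph{Arthur type} $\lambda(\rho)$ of a semisimple representation $\rho$ is the largest type of such a decomposition, for the dominance order.
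\end{adefinition}

A largest type exists by Lemma~\ref{segments}. For a partition $\lambda$ of $n$ and $0\le a\le n$, put
\[
r_a(\lambda)=\max\Big\{\sum_s a_s(\lambda_s-a_s)\ \Big|\ 0\le a_s\le\lambda_s,\ \sum_s a_s=a\Big\},\qquad r(\lambda)=\sum_{\tau\in\Sigma}r_{p_\tau}(\lambda).
\]
Equivalently, $r(\lambda)$ is the highest weight of $SL_2$ on $\bigotimes_\tau\bigwedge^{p_\tau}\mathbb C^n$, when $\mathbb C^n$ is the sum of irreducible representations of dimensions $\lambda_s$. Here is our main result.

\begin{atheorem}\label{main}
Assume that $\ell>n$ and that $\ell$ is unramified in $F$. If $\m$ occurs in $H^i(S_K,\F_\ell)$, then
\[
|i-d|\le r(\lambda(\rho_\m)).
\]
In particular, if $i\ne d$, then $\rho_\m$ contains $\sigma\oplus\sigma\omega$ for some irreducible $\sigma$.
\end{atheorem}

This is a special case of a statement for all $\ell$. Let $F_\Sigma\subset\mathbb C$ be the compositum of the fields $\tau(F)$, $\tau\in\Sigma$, and define $F\subset F'\subset F(\zeta_\ell)$ by $\omega(G_{F'})=\omega(G_{F_\Sigma})$. One has $F'=F$ if $\ell$ is unramified in $F$, if $F/\Q$ is Galois, or if $\Sigma$ has one element.

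\begin{atheorem}\label{general}
Let $\ell$ be any prime, and let $\m$ occur in $H^i(S_K,\F_\ell)$. Then $|i-d|\le r(\lambda)$ in each of the following cases.
\begin{enumerate}
\item $\lambda=\lambda(\rho_\m|_{G_{F(\zeta_\ell)}})$.
\item $\lambda=\lambda((\rho_\m|_{G_{F_v}})^{\mathrm{ss}})$ for a single finite place $v\nmid\ell$ of $F$ which splits completely in $F'$, and at which $\rho_\m$ is unramified.
\item $\lambda=\lambda(\rho_\m|_{G_{F'}})$, provided that either $[F(\zeta_\ell):F']\ge n$, or no irreducible constituent of $\rho_\m|_{G_{F'}}$ is induced from a proper subgroup.
\end{enumerate}
\end{atheorem}

\begin{aremark}
The number $r(\lambda)$ is the bound from characteristic $0$. The cohomological representations of $U(p_\tau,q_\tau)$ with Arthur $SL_2$ of type $\lambda$ are attached to Levi subgroups $\prod_sU(a_s,\lambda_s-a_s)$, and their cohomology extends to distance exactly $\sum_sa_s(\lambda_s-a_s)$ from the middle degree, \cite{VZ84}, \cite[\S\S5, 9]{Art89}.
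\end{aremark}

\begin{aremark}
The bounds hold at all levels at once. By Hochschild--Serre and Poincar\'e duality, they therefore hold with coefficients in any finite automorphic $\Z_\ell$-local system, and then in any lattice in an automorphic $\Q_\ell$-local system. When the bound is $0$, the localized cohomology of such a lattice is torsion-free.
\end{aremark}

\begin{aremark}
The theorem of \cite{CS17} has been strengthened and extended to other Shimura varieties by Koshikawa, \cite{Kos}, Hamann and Lee, \cite{HL}, Daniels, van Hoften, Kim and Zhang, \cite{DHKZ}, and Yang and Zhu, \cite{YZ}. These results need a rational prime at which the local parameter is generic, and there may be none. For example, if $\sigma$ is irreducible with values in $SO_3$ and $\omega^3\neq1$, then every element has the eigenvalues $\omega(g),1,\omega(g)^{-1}$ on $\omega\oplus\sigma\oplus\omega^{-1}$, while the Arthur type is $(1^5)$. Theorem~\ref{main} also shows that genericity at one place of $F$ is enough in any signature, even if the place is ramified or divides $\ell$. Conditions above $\ell$ were used by Emerton and Gee, \cite{EG15}.
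\end{aremark}

\begin{aremark}
For Harris--Taylor Shimura varieties, Boyer bounds the degrees in terms of one Satake parameter, \cite{Boy19}, and treats irreducible $\rho_\m$ when $[F(\zeta_\ell):F]>n$, \cite{Boy}. Caraiani and Tamiozzo, \cite{CT23}, bound the degrees at non-generic parameters for Hilbert modular varieties, and Koshikawa and Shin, \cite{KS}, make general conjectures in terms of local parameters. The question of Emerton recalled in the introduction of \cite{CS17} concerns irreducible $\rho_\m$. It is covered by Theorem~\ref{general}~(1) for every $\ell$, since the restriction to $G_{F(\zeta_\ell)}$ is then multiplicity-free.
\end{aremark}

\begin{aremark}
We expect Theorem~\ref{main} to hold with no condition on $\ell$. Theorem~\ref{general}~(1) proves this when $\ell=2$, and more generally when $\zeta_\ell\in F$. We do not prove it in full when $F'\ne F$, or when $1<[F(\zeta_\ell):F]<n$ and $\rho_\m$ has an induced constituent.
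\end{aremark}

\textbf{The rough idea.} The geometry at an auxiliary prime gives information on the eigenvalues of one Frobenius element. As the example above shows, this does not suffice, because the image of $\rho_\m$ may be too small. We enlarge it by deforming the lowest nonzero cohomology group. When Taylor--Wiles primes are added to the level, the dual of this group keeps a bounded number of generators and relations over the ring of diamond operators. Its support therefore has bounded codimension, and carries a Galois representation in characteristic $\ell$ whose Zariski closure contains many tori. If the conditions on Frobenius elements are polynomial identities, independent of the prime and of the level, then they hold on this Zariski closure. Specializing back, we find that they hold for suitable \emph{linear combinations} of elements of the image of $\rho_\m$. This is strong enough to decompose $\rho_\m$.

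\textbf{The precise ideas.} In Section~\ref{sec:whittaker} we bound the degrees in which a degenerate Whittaker model at $p$ can occur. Following Rodier and M\oe glin--Waldspurger, \cite{MW87}, we replace the Whittaker character attached to a nilpotent $Y$ by a character of a deep congruence subgroup. We show that the resulting local system has no cohomology away from the preimage, under the Hodge--Tate period map, of the fixed locus of $Y$. The computation uses geometric Sen theory, which goes back to Faltings, cf.~\cite{LZ17}, \cite{Pan22}, \cite{RC}.

In Section~\ref{sec:relations} we turn this into identities between Hecke operators. The use of a Hecke operator that kills cohomology outside the middle degree at all levels appears in \cite{AHTW}. The operator there contains a constant which vanishes modulo $\ell$ when $p\equiv1\bmod\ell$, and only detects genericity.

Section~\ref{sec:patching} constructs the deformation. We use Taylor--Wiles primes with parahoric level as in Thorne's work, \cite{Tho12}, patch presentations as Calegari and Geraghty do, \cite{CG18}, and take limits along an ultrafilter as in \cite{Sch18}. No Selmer groups occur, so no adequacy hypothesis is needed. Section~\ref{sec:final} contains the group theory and the end of the proof.

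\textbf{Notation and conventions.} We put $k=\bar\F_\ell$, and write $G_L$ for the absolute Galois group of a field $L$. Frobenius elements are geometric, and correspond to uniformizers. An $\ell'$-element or $\ell'$-group is one of order prime to $\ell$. A composition $\kappa$ of $n$ cuts $\{1,\dots,n\}$ into consecutive blocks, and $\kappa^t$ is the transpose of the underlying partition. For a tuple $\lambda=(\lambda_\tau)_{\tau\in\Sigma}$ of partitions, we put $r(\lambda)=\sum_\tau r_{p_\tau}(\lambda_\tau)$.

\section{Whittaker models and the Hodge--Tate period map}\label{sec:whittaker}

This section is purely geometric; no localization at $\m$ takes place.

\subsection{Setup}

Regard $S_K$ as a variety over $\bar\Q\subset\mathbb C$. Fix an odd prime $p\ne\ell$ at which the PEL datum is unramified, and an embedding $\bar\Q\hookrightarrow\mathbb C_p$ which sends $F_\Sigma$ into $\Q_p$. The elements of $\Sigma$ induce distinct places $v_\tau$ of $F$ of degree one, and the corresponding factors give a decomposition
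\[
G(\Q_p)=GL_n(\Q_p)^\Sigma\times G'.
\]
Let $K_m\subset G(\Z_p)$ be the principal congruence subgroup of level $p^m$. Fix a sufficiently small $K^p$. Let $X_m$ be the adic space of $S_{K_mK^p}$ over $\mathbb C_p$, and let $\tilde X\sim\varprojlim X_m$ be the perfectoid Shimura variety. The Hodge--Tate period map of \cite[Theorem 2.1.3]{CS17} takes the form
\[
\pi_{HT}:\tilde X\to\Fl=\prod_{\tau\in\Sigma}\mathrm{Gr}(p_\tau,n).
\]

Let $\kappa=(\kappa_\tau)_{\tau\in\Sigma}$ be a tuple of compositions of $n$. Let $Y_\tau$ be the sum of the elementary matrices $E_{i+1,i}$ for which $i$ and $i+1$ lie in the same block of $\kappa_\tau$. For a tuple of matrices $A=(A_\tau)$, put $\langle A\rangle=\sum_\tau\tr(Y_\tau A_\tau)$. Fix $\psi:\Q_p\to k^\times$ with kernel $\Z_p$, and let $U\subset GL_n(\Q_p)^\Sigma$ be the upper triangular unipotent subgroup. We have the characters
\[
\psi_\kappa(u)=\psi(\langle u-1\rangle)\ \text{ of }U,\qquad \psi_m(g)=\psi(p^{-2m}\langle g-1\rangle)\ \text{ of }K_m.
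\]
The second defines a local system $\cL_m$ of rank one on $X_m$. Our goal is the following theorem.

\begin{thm}\label{whittaker}
If $|i-d|>r(\kappa^t)$, then the $(U,\psi_\kappa)$-coinvariants of $\varinjlim_mH^i(X_m,k)$ vanish.
\end{thm}

\subsection{Local systems on discs}

Let $C$ be a complete algebraically closed extension of $\mathbb C_p$, and let $\B$ be the closed unit disc, with coordinate $T$. We fix $\Z_p(1)\cong\Z_p$. The Kummer class of an invertible function $f$ is then a homomorphism $[f]$ from the fundamental group to $\Z_p$.

\begin{lemma}\label{retract}
Let $\mathcal E$ be a $k$-local system on an affinoid rigid space $\cW$ over $C$. Let $a:\B\times\cW\to\cW$ restrict to the identity at $T=0$. Assume that $R\Gamma(\B_x,a_x^\ast\mathcal E)=0$ for every geometric point $x$ of $\cW$ of rank one. Then $R\Gamma(\cW,\mathcal E)=0$.
\end{lemma}

\begin{proof}
The higher direct images of $a^\ast\mathcal E$ along the projection to $\cW$ are overconvergent, and their stalks are the cohomology groups of the fibres, \cite[Propositions 8.2.3 and 2.6.1]{Hub96}. Hence $R\Gamma(\B\times\cW,a^\ast\mathcal E)=0$. Pullback along $a$ and restriction to $T=0$ exhibit $R\Gamma(\cW,\mathcal E)$ as a retract of this complex.
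\end{proof}

\begin{lemma}\label{kummer}
Let $f\in C\langle T\rangle^\times$ and $\beta\in C$ satisfy $\|f'/f-\beta\|<|\beta|$ and $|\beta|\ge|p^{m-1}|$. Then the local system $\psi(p^{-m}[f])$ on $\B$ has no cohomology.
\end{lemma}

\begin{proof}
Put $\varpi=\zeta_p-1$ and $\epsilon=p^m\varpi/\beta$, so that $|\epsilon|<|p|$. We apply Lemma~\ref{retract} to $a(T,x)=x+\epsilon T$. Write $\beta^{-1}(f'/f)(x+T)=\sum c_iT^i$, with $|c_0|=1$ and $|c_i|\le1$. Then
\[
f(x+\epsilon T)=f(x)\exp(p^m\varpi T_1),\qquad T_1=\sum_{i\ge0}\frac{c_i\epsilon^i}{i+1}T^{i+1},
\]
and $T_1$ is a coordinate on the unit disc. The pullback of the local system thus belongs to a nontrivial character of the $\mu_p$-cover $z^p=\exp(p\varpi T_1)$. The function $\exp(p\varpi T_1)$ identifies the unit disc with $\{|w-1|\le|\varpi|^p\}$, so this cover is the disc $\{|z-1|\le|\varpi|\}$. Its cohomology is $k$ in degree $0$, with trivial action of $\mu_p$.
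\end{proof}

We will compute $f'/f$ on the circle $|T|=1$. Let $\cR=\cO_C\langle T^{\pm1}\rangle$, let $\pi_1$ be the fundamental group of the circle, and let $\tilde\cR$ be the completed ring of power-bounded functions on its universal pro-finite \'etale cover. Congruences modulo $p^a$ refer to the submodule $p^a\tilde\cR$ of $\tilde\cR[1/p]$.

\begin{lemma}\label{faltings}
Let $y\in\tilde\cR[1/p]$.
\begin{enumerate}
\item If $\gamma y\equiv y\bmod p^a$ for all $\gamma\in\pi_1$, then $y$ is congruent modulo $p^{a-1}$ to an element of $\cR[1/p]$.
\item Let $u_i\in\cR[1/p]$ and $f_i\in\cR[1/p]^\times$. If $\sum u_i[f_i](\gamma)\equiv\gamma y-y\bmod p^a$ for all $\gamma\in\pi_1$, then $\sum u_if_i'/f_i\equiv0\bmod p^{a-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Faltings' computation, in the form of \cite[Lemmas 5.5, 5.6]{Sch13} and \cite[Lemma 3.24]{Sch12}. It says that $\tilde\cR^{\pi_1}=\cR$, that multiplication by $[T]$ embeds $\cR$ into $H^1_{\mathrm{cont}}(\pi_1,\tilde\cR)$ with cokernel killed by $p$, and that $[f]=(Tf'/f)[T]$ after inverting $p$. This gives (2). It also shows that the torsion in $H^1$ is killed by $p$. Applying this to the cocycle $p^{-a}(\gamma y-y)$ gives (1).
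\end{proof}

\subsection{Vanishing away from the fixed locus}

Let $\Fl^Y\subset\Fl$ be the closed subvariety of tuples $(W_\tau)$ with $Y_\tau W_\tau\subset W_\tau$. We can cover $X_1$ by affinoids $\cU$, defined over finite extensions of $\Q_p$, which have toric coordinates $t_1,\dots,t_d$ and on which the graded pieces of the Hodge filtration are free. Let $\tilde\cU\subset\tilde X$ be the preimage of $\cU$. Adjoining all $p$-power roots of the $t_i$ gives a cover $\tilde\cU_\infty\to\cU$ with group $K_1\times\Z_p^d$.

\begin{lemma}\label{period}
There are $\theta_1,\dots,\theta_d\in M_n(\cO(\cU))^\Sigma$ and $\Omega\in GL_n(\hat\cO(\tilde\cU_\infty))^\Sigma$ such that $(g,z)\in K_1\times\Z_p^d$ acts by
\[
(g,z)\cdot\Omega=g^{-1}\Omega\,\big(1+\textstyle\sum_iz_i\theta_i\big).
\]
The functions $\langle\Omega\theta_i\Omega^{-1}\rangle$ descend to $\tilde\cU$, and their common zero locus is $\tilde\cU\cap\pi_{HT}^{-1}(\Fl^Y)$.
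\end{lemma}

\begin{proof}
Let $\mathbb L$ be the summand of rank $n$ of the Tate module of the universal abelian variety which belongs to $v_\tau$. Let $\mathcal H=\mathcal H^{-1}\oplus\mathcal H^0$ be the associated graded of its de Rham bundle. Take $\mathrm{gr}^0$ in the de Rham comparison isomorphism, \cite[Theorem 8.8]{Sch13}. This gives
\[
\mathbb L\otimes\mathrm{gr}^0\cO\mathbb B_{\mathrm{dR}}\cong\mathcal H\otimes\mathrm{gr}^0\cO\mathbb B_{\mathrm{dR}},
\]
compatibly with Higgs fields. The Higgs field of $\mathcal H$ is the Kodaira--Spencer map $\sum_i\theta_i\,d\log t_i$, with $\theta_i:\mathcal H^0\to\mathcal H^{-1}$; in particular $\theta_i\theta_j=0$. By \cite[Corollary 6.15]{Sch13}, $\mathrm{gr}^0\cO\mathbb B_{\mathrm{dR}}=\hat\cO[Z_1,\dots,Z_d]$ over $\tilde\cU_\infty$, where $\Z_p^d$ acts by translation and the Higgs field is $-\sum_i\partial/\partial Z_i\,d\log t_i$. Thus $\mathbb L\otimes\hat\cO$, which is the kernel of the Higgs field, equals $(1+\sum_iZ_i\theta_i)(\mathcal H\otimes\hat\cO)$. A basis of $\mathcal H$ therefore gives a basis of $\mathbb L\otimes\hat\cO$. Let $\Omega_\tau$ express it in the tautological basis of $\mathbb L$. The transformation rule follows, and so does the invariance of $\Omega\theta_i\Omega^{-1}$ under $\Z_p^d$.

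The matrix $\Omega_\tau$ carries $\mathcal H^{-1}$ to the Hodge--Tate filtration $W_\tau$, cf.~\cite[\S2.2]{CS17}. The Kodaira--Spencer map identifies the tangent bundle with $\bigoplus_\tau\Hom(\mathcal H^0_\tau,\mathcal H^{-1}_\tau)$. Hence, at each point, the $\Omega\theta_i\Omega^{-1}$ form a basis of $\bigoplus_\tau\Hom(C^n/W_\tau,W_\tau)$. This space is orthogonal to $Y$ exactly when $Y_\tau W_\tau\subset W_\tau$ for all $\tau$.
\end{proof}

A quasicompact open $\cV\subset\tilde X$ is the preimage of an open $\cV_m\subset X_m$ for all large $m$.

\begin{prop}\label{stationary}
If $\pi_{HT}(\cV)$ does not meet $\Fl^Y$, then $R\Gamma(\cV_m,\cL_m)=0$ for all large $m$.
\end{prop}

\begin{proof}
We may assume that $\cV\subset\tilde\cU$, that $u=\langle\Omega\theta_1\Omega^{-1}\rangle$ is invertible on $\cV$, that $\cW=\cV_{m_0}$ is affinoid for some $m_0\ge1$, and that some $u_0\in\cO(\cW)$ satisfies $\|u-u_0\|<\eta$, where $\eta=\|u^{-1}\|^{-1}$. Indeed, up to renumbering the $t_i$, these conditions hold locally and pass to finite intersections, so we can use the Mayer--Vietoris spectral sequence of a finite cover.

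The derivation $\partial=t_1\partial/\partial t_1$ of $\cO(\cW)$ is bounded. For $s_0$ large and $s\ge s_0$, the series $\exp(\log(1+p^sT)\partial)$ therefore defines a map $a_s:\B\times\cW\to\cW$, which is the identity at $T=0$, with
\[
a_s^\ast t_1=(1+p^sT)t_1,\qquad a_s^\ast t_i=t_i\ \ (i>1),\qquad\|a_s^\ast u_0-u_0\|<\eta.
\]
A $\mu_p$-cover of a closed disc is given by a function $f$ with $f(0)=1$ and $\|f-1\|<1$. Since $p\ge3$, it splits once the radius is multiplied by $|p|^{3/2}$. Now $\cV_m\to\cW$ is a tower of $m-m_0$ covers whose groups are elementary abelian $p$-groups. Put $s=s_0+\lceil3m/2\rceil$. Then this tower splits over each disc $a_{s,x}:\B_x\to\cW$. We apply Lemma~\ref{retract} to $a_s$ and the pushforward of $\cL_m$. It remains to prove that $R\Gamma(\B_x,b^\ast\cL_m)=0$ for each lift $b:\B_x\to\cV_m$ of $a_{s,x}$.

Below, $c$ denotes integers which are independent of $m$, $x$ and $b$. They come from bounds for $\Omega^{\pm1}$ and $\theta_1$ on the quasicompact space $\tilde\cU_\infty$. Lift $b$ to a map from the universal cover of $\B_x$ to $\tilde\cU_\infty$. An element $\gamma$ of the fundamental group then acts through some $g_\gamma\in K_m$, and through $(z_\gamma,0,\dots,0)$, where $z_\gamma=[1+p^sT](\gamma)\in p^m\Z_p$. By Kummer theory, there is an invertible function $f$ on $\B_x$ with
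\[
\langle g_\gamma-1\rangle\equiv p^m[f](\gamma)\bmod p^{2m},
\]
and $b^\ast\cL_m=\psi(p^{-m}[f])$.

Restrict to the circle. By Lemma~\ref{period}, $\gamma\Omega\equiv\Omega\bmod p^{m-c}$. Lemma~\ref{faltings}~(1) gives a tuple of matrices $\Omega_0$ over $\cR[1/p]$ with $\Omega\equiv\Omega_0\bmod p^{m-c}$. For $m$ large it is invertible, and $\Xi=\Omega\Omega_0^{-1}\equiv1\bmod p^{m-c}$. We have
\[
g_\gamma\,\gamma(\Xi)=\Xi\,(1+z_\gamma\Omega_0\theta_1\Omega_0^{-1}).
\]
All four factors are congruent to $1$ modulo $p^{m-c}$. Expand, and apply $\langle\,\cdot\,\rangle$. With $y=\langle\Xi\rangle$ and $u_1=\langle\Omega_0\theta_1\Omega_0^{-1}\rangle\in\cR[1/p]$, we get
\[
p^m[f](\gamma)+\gamma y-y\equiv u_1\,[1+p^sT](\gamma)\bmod p^{2m-c}.
\]
By Lemma~\ref{faltings}~(2),
\[
f'/f\equiv p^{s-m}u_1/(1+p^sT)\bmod p^{m-c}.
\]
Here $u_1\equiv u\bmod p^{m-c}$, and $\|u-u_0(x)\|<\eta\le|u_0(x)|$ on the circle. Put $\beta=p^{s-m}u_0(x)$. Its valuation is $m/2$ up to a bounded error. Thus, for $m$ large, $|\beta|\ge|p^{m-1}|$, and $\|f'/f-\beta\|<|\beta|$ on the circle, hence on the disc. We conclude by Lemma~\ref{kummer}.
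\end{proof}

\subsection{The bound on degrees}

\begin{proof}[Proof of Theorem~\ref{whittaker}]
Put $r=r(\kappa^t)$. We first check that $\dim\Fl^Y\le r$. Let $M=\mathbb C_p^n$, as a module over a polynomial ring through $Y_\tau$, and put $\lambda=\kappa_\tau^t$. Let $N$ be a submodule of dimension $p_\tau$, and let $(a_s)$ be the transpose of its Jordan type. Then $a_s\le\lambda_s$, and the submodules isomorphic to $N$ form a variety of dimension
\[
\dim\Hom(N,M)-\dim\End(N)=\sum_sa_s(\lambda_s-a_s)\le r_{p_\tau}(\lambda).
\]

Call an open subset of $\Fl$ \emph{good} if its preimage under $\pi_{HT}$ comes from an affinoid open of $X_m$ for all large $m$. Every point has a basis of good neighbourhoods, stable under passage to rational subsets, by \cite[Theorem IV.1.1]{Sch15}; cf.~the proof of \cite[Proposition 6.1.3]{CS17}. Goodness is preserved by finite intersections and by $G(\Q_p)$. A small polydisc around the origin of the big cell is good. Using the diagonal torus, the big cell is thus an increasing union of good polydiscs. Since $G(\Q_p)$ is Zariski dense, any finite set of points lies in a translate of the big cell. By induction on the dimension, $r+1$ translates cover $\Fl^Y$. By quasicompactness, $\Fl^Y$ then lies in a union $\mathcal D$ of $r+1$ good opens. The complement of $\mathcal D$ lies in a quasicompact open $\mathcal D'$ disjoint from $\Fl^Y$.

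By Proposition~\ref{stationary}, $\cL_m$ has no cohomology over $\mathcal D'$ or over $\mathcal D\cap\mathcal D'$ when $m$ is large. Over an affinoid of dimension $d$ it has no cohomology above degree $d$, \cite[Theorem 7.3]{BM21}. By Mayer--Vietoris, $H^i(X_m,\cL_m)=0$ for $i>d+r$ and $m$ large. The same holds for $\cL_m^{-1}$, replacing $\psi$ by $\psi^{-1}$. By Poincar\'e duality, both groups also vanish for $i<d-r$. Thus, if $|i-d|>r$, the representation $\pi=\varinjlim H^i(X_m,k)$ does not contain the character $\psi_m$ of the pro-$p$-group $K_m$ for any large $m$.

Suppose that $v\in\pi$ has nonzero image in $\pi_{U,\psi_\kappa}$. Let $t=\mathrm{diag}(1,p^2,\dots,p^{2n-2})$ in each factor $GL_n(\Q_p)$, and transport $\psi_m$ to $K_m'=t^mK_mt^{-m}$. The group $K_m'$ is the product of $K'_m\cap U$, where the character is $\psi_\kappa$, and of a group which is lower triangular in the factors $GL_n(\Q_p)$, where the character is trivial. The second group shrinks to $\{1\}$, so it fixes $v$ for large $m$. The projection of $v$ to the eigenspace of $K'_m$ then has the same image as $v$ in $\pi_{U,\psi_\kappa}$. It is therefore nonzero, a contradiction.
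\end{proof}

\section{Relations between Hecke operators}\label{sec:relations}

The goal of this section is to deduce from the vanishing of Whittaker models a set of relations which depends on $p$ only through its class modulo $\ell$. We refer to \cite{HKP10} for the facts on Iwahori--Hecke algebras.

\subsection{Stable ideals}

Let $q\in\F_\ell^\times$. Let $R$ be the ring of Laurent polynomials over $\F_\ell$ in variables $x_{\tau,i}$, for $\tau\in\Sigma$ and $1\le i\le n$, and let $W=S_n^\Sigma$. We drop $\tau$ from the notation when possible. The affine Hecke algebra with parameter $q$ acts on its polynomial representation $R$, and the generator attached to the transposition $s_i$ acts by
\[
T_if=qf-(x_i-qx_{i+1})\frac{f-s_if}{x_i-x_{i+1}}.
\]
An ideal is \emph{stable} if it is preserved by all $T_i$. For consecutive variables $y_1,\dots,y_b$, put $\Delta(y_1,\dots,y_b)=\prod_{i<i'}(y_i-qy_{i'})$. Macdonald's formula for the antisymmetrizer reads
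\begin{equation}\label{macdonald}
\sum_{w\in S_b}(-q)^{-l(w)}T_wf=q^{-b(b-1)/2}\,\Delta(y_1,\dots,y_b)\,\frac{\sum_{w\in S_b}\mathrm{sgn}(w)\,wf}{\prod_{i<i'}(y_i-y_{i'})}.
\end{equation}
For a tuple $\kappa$ of compositions, let $\Delta_\kappa$ be the product of the $\Delta$'s of all its blocks. For an integer $j$, take the smallest stable ideal containing $\Delta_\kappa$ for all $\kappa$ with $r(\kappa^t)<j$, and let $J_{q,j}$ be its intersection with $R^W$. This is a homogeneous ideal.

Let $Z_{\lambda,q}\subset\mathbb G_m^n/S_n$ be the closed subvariety of multisets which are unions of strings $\{\alpha_s,q\alpha_s,\dots,q^{\lambda_s-1}\alpha_s\}$. Note that $Z_{\lambda,q}=Z_{\lambda,q^{-1}}$. We also write $Z_{\lambda,q}$ for its preimage in $GL_n$. The next lemma is a version for ideals of Zelevinsky's theory of highest derivatives, \cite[\S8]{Zel80}.

\begin{lemma}\label{zeros}
The zero set of $J_{q,j}$ lies in the union of the varieties $\prod_\tau Z_{\lambda_\tau,q}$, over all tuples $\lambda$ with $r(\lambda)\ge j$.
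\end{lemma}

\begin{proof}
Extend scalars to $k$, and let $\n\subset R^W$ be a maximal ideal containing $J_{q,j}$. Add $\n R$ to the stable ideal which defines $J_{q,j}$. The result $\fa$ is stable, and it is a proper ideal because $R$ is finite over $R^W$. Order compositions lexicographically, and choose $\kappa$ maximal with $\Delta_\kappa\notin\fa$. Then $r(\kappa^t)\ge j$. Let $x$ be a zero of the proper ideal $(\fa:\Delta_\kappa)$. It lies over $\n$, so it suffices to show that $x\in\prod_\tau Z_{\kappa_\tau^t,q}$.

Consider two consecutive blocks of some $\kappa_\tau$. Let $P(X)$ and $Q(X)$ be the monic polynomials whose roots are their variables, and call the variables of the second block $y_1,\dots,y_b$. Moving $y_1$ to the first block gives a larger tuple $\kappa'$, so $\Delta_{\kappa'}\in\fa$. We can write
\[
\Delta_\kappa=\Theta\,\Delta(y_1,\dots,y_b),\qquad\Delta_{\kappa'}=\pm\Theta\,P(qy_1)\,\Delta(y_2,\dots,y_b),
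\]
where $\Theta$ does not involve the $y_i$. For $s\ge0$, let $f=\Theta\,y_1^sP(qy_1)\prod_{i\ge2}y_i^{b-i}$. By \eqref{macdonald}, the antisymmetrizer of $y_2,\dots,y_b$ sends $f$ to a unit times $\Delta_{\kappa'}$. The antisymmetrizer of $y_1,\dots,y_b$ is a left multiple of this one, so it also sends $f$ into $\fa$. By \eqref{macdonald} again,
\[
\Delta_\kappa\sum_{i=1}^b\frac{y_i^sP(qy_i)}{Q'(y_i)}\in\fa.
\]
The sum is the coefficient of $X^{-s-1}$ in the expansion of $P(qX)/Q(X)$ at infinity. All these coefficients vanish at $x$, so $Q(X)$ divides $P(qX)$ there. In other words, $q$ times each block of $x$ is contained, as a multiset, in the preceding block. Following the entries from block to block gives strings of lengths $\kappa_\tau^t$.
\end{proof}

\subsection{Spherical vectors}

Fix $p^{1/2}\in k$, and identify the spherical Hecke algebra of $GL_n(\Q_p)^\Sigma$ over $k$ with $R^W\otimes k$.

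\begin{prop}\label{annihilate}
Let $\pi$ be a smooth $k$-representation of $GL_n(\Q_p)^\Sigma$ such that $\pi_{U,\psi_\kappa}=0$ whenever $r(\kappa^t)<j$. Then $J_{p,j}$ kills every spherical vector of $\pi$.
\end{prop}

\begin{proof}
Let $I$ be the Iwahori subgroup. The ring $R$ acts on $\pi^I$ through Bernstein's embedding, and this extends the action of $R^W$ on spherical vectors. The map from $\pi^I$ to the normalized Jacquet module $\pi_U$ is $R$-linear. It is injective, because the Hecke operators of dominant cocharacters are invertible. Let $v$ be spherical, with image $\bar v\in\pi_U$. The map $f\mapsto fv$ from the polynomial representation to $\pi^I$ commutes with the $T_i$, so the annihilator $\fa\subset R$ of $v$ is stable. It suffices to show that $\Delta_\kappa\bar v=0$ if $\pi_{U,\psi_\kappa}=0$.

By Frobenius reciprocity, $\pi$ maps to the normalized induction of $\pi_U$ from the Borel subgroup, and $v$ goes to the spherical function with value $\bar v$ at $1$. Compose this map with the Jacquet integral of the Levi subgroup defined by $\kappa$, understood as the stable value of integrals over large compact open subgroups. We get a map $\pi\to\pi_U$ which factors through $\pi_{U,\psi_\kappa}$, and hence vanishes. By the Casselman--Shalika formula, \cite{CS80}, it sends $v$ to $\prod(1-p^{-1}x_i/x_{i'})\,\bar v$, where $i<i'$ run over pairs in the same block. This formula holds for the universal unramified character, \cite[\S6]{HKP10}, so it is an identity over $\Z[p^{\pm1/2},\mu_{p^\infty}]$ and can be specialized to $k$. The product is a unit times $\Delta_\kappa$.
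\end{proof}

\section{Deforming the lowest cohomology group}\label{sec:patching}

In this section, we construct a deformation of $\rho_\m$ with large monodromy which still satisfies the relations of Section~\ref{sec:relations}.

\subsection{Galois representations}\label{galois}

Given a level $K$, choose a finite set of primes $S\ni\ell$ outside which the datum is unramified and $K$ is hyperspecial. Let $\Spl$ be the set of places of $F$ above primes outside $S$ that split in $\mathcal K$. For $v\in\Spl$, we have the factor $GL_n(F_v)$ of the kernel of the similitude character, its usual Hecke operators $T_{i,v}$, and the polynomial
\[
P_v(X)=\sum_{i=0}^n(-1)^iq_v^{i(i-1)/2}T_{i,v}X^{n-i}.
\]

Fix a system of eigenvalues $\m$, with values in a finite field $\F\subset k$. For any neat $K$, let $H^i(K)$ be the summand of $H^i(S_K,\F)$ on which the $T_{i,v}$ have these generalized eigenvalues for almost all $v$. Let $i_0$ be the least integer such that $H^{i_0}(K)\ne0$ for \emph{some} neat $K$, and put
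\[
j=d-i_0,\qquad\Pi=\varinjlim_KH^{i_0}(K).
\]
We want to bound $j$ from above, so we assume $j>0$. By Hochschild--Serre, $H^{i_0}(K)=\Pi^K$ for every neat $K$. From now on we fix $K$, sufficiently small, with $\Pi^K\ne0$.

We use two known results. The first combines base change with the construction of Galois representations for conjugate self-dual representations, cf.~\cite[\S\S5.5--5.6]{CS17}. For base change, see \cite{Shi14} in the hermitian case, and \cite{CL99}, \cite[\S VI.2]{HT01}, \cite[Appendice A]{Far04} for division algebras. The second is \cite[Theorem IV.3.1]{Sch15}, applied to holomorphic forms of large weight.\footnote{Scholze works with the kernel of the similitude character. The space $S_K$ is a finite disjoint union of locally symmetric spaces for this subgroup, which contains all the Hecke operators we use.} We fix $\bar\Q_\ell\cong\mathbb C$.

\begin{thm}\label{known}
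\begin{enumerate}
\item Let $\pi$ be an automorphic representation of $G$ which is cohomological for some algebraic representation. There is a continuous $\rho_\pi:G_F\to GL_n(\bar\Q_\ell)$ which, at every $v\in\Spl$, corresponds to $\pi_v|\det|^{(1-n)/2}$ under the local Langlands correspondence, up to semisimplification.
\item Let $M\subset\varinjlim_{K_\ell}H^i(S_{K_\ell K^\ell},\F_\ell)$ be a finite subgroup. There are finitely many $\pi$ as in (1) such that $M$ is killed by every integral Hecke operator at places of $\Spl$ which kills all the spaces $\pi^{K^\ell}$.
\end{enumerate}
\end{thm}

Let $Q\subset\Spl$ be a finite set of places with distinct residue characteristics, such that $q_w\equiv1\bmod\ell$ for $w\in Q$. Choose square roots $q_w^{1/2}$ which reduce to $1$. Let $K(Q)\subset K$ be obtained by replacing $GL_n(\cO_{F_w})$ by the pro-unipotent radical $I_w^+$ of the Iwahori subgroup, for $w\in Q$. For $\alpha\in F_w^\times$, Bernstein's embedding gives commuting Hecke operators $e_1(\alpha),\dots,e_n(\alpha)$ of level $I_w^+$. They correspond to the action of the diagonal torus on the normalized Jacquet module, cf.~\cite[\S2.2]{ACC}. Determinants are meant in the sense of \cite{Che14}.

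We extend each $\tau\in\Sigma$ to an isomorphism $\bar F\cong\bar\Q$. Conjugation by it gives an open embedding $G_{F_\Sigma}\to G_F$, written $g\mapsto g^\tau$.

\begin{prop}\label{determinant}
Let $\T\subset\End(\Pi^{K(Q)})$ be the $\F$-algebra generated by the $T_{i,v}$, for $v\in\Spl$ of residue characteristic prime to $Q$. There is a continuous $n$-dimensional determinant $D$ of $G_F$ with values in $\T$, with the following properties.
\begin{enumerate}
\item For these $v$, one has $D(X-\Frob_v)=P_v(X)$.
\item If $w\in Q$, and $g$ is an element of the Weil group at $w$ with image $\alpha\in F_w^\times$, then $D(X-g)=\prod_i(X-e_i(\alpha))$.
\item For all $g\in G_{F_\Sigma}$, the ideal $J_{\omega(g)^{-1},j}$ vanishes on the tuple $(D(X-g^\tau))_{\tau\in\Sigma}$.
\end{enumerate}
\end{prop}

\begin{proof}
In characteristic $0$, the coefficients of $\prod_i(X-|\alpha|^{(1-n)/2}e_i(\alpha))$ are central Hecke operators. They act on $\pi^{K(Q)^\ell}$ through the coefficients of $\det(X-\rho_\pi(g))$. Apply Theorem~\ref{known}~(2) to $\Pi^{K(Q)}$, which embeds into the colimit over $K_\ell$. The algebra generated by these operators and the $T_{i,v}$ then acts on $\Pi^{K(Q)}$ through its image in a finite product $\prod_\pi\bar\Q_\ell$. This image is finite over $\Z_\ell$. By Chebotarev, it contains the coefficients of all characteristic polynomials of $\prod_\pi\rho_\pi$, and is generated by the $T_{i,v}$. It thus carries a determinant, \cite[Corollary 1.14]{Che14}. This gives $D$, with (1) and (2).

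For (3), use Chebotarev to find a large prime $p$ and an embedding $\bar\Q\hookrightarrow\mathbb C_p$ whose Frobenius agrees with $g$ on a Galois number field containing $F_\Sigma(\zeta_\ell)$ and the field cut out by $D$. Then $p\equiv\omega(g)^{-1}$ and $D(X-g^\tau)=P_{v_\tau}(X)$. By Theorem~\ref{whittaker} and Proposition~\ref{annihilate}, $J_{p,j}$ kills $\Pi^{K(Q)}$. The roots of $P_{v_\tau}$ are the $p^{(n-1)/2}x_{\tau,i}$, and $J_{p,j}$ is homogeneous, so (3) follows.
\end{proof}

Every residual determinant of $D$ is that of $\rho=\rho_\m$. In particular, $\T$ is local. We enlarge $\F$ so that it contains the eigenvalues of all elements of $\rho(G_F)$.

\subsection{Auxiliary primes}

Let $w\in\Spl$ satisfy $q_w\equiv1\bmod\ell^N$, with $N\ge1$. Let $\alpha_1,\dots,\alpha_s$ be the distinct eigenvalues of $\rho(\Frob_w)$, and let $n_1,\dots,n_s$ be their multiplicities. Let $\sP\subset GL_n(\cO_{F_w})$ be the parahoric subgroup with these blocks. The determinants of the blocks give a surjection $\sP\to\mathsf D_w=(\Z/\ell^N)^s$; let $\sP_1$ be its kernel. Fix a uniformizer $\varpi_w$, and put $x_i=e_i(\varpi_w)$ and $W_\sP=\prod S_{n_i}$. Consider the rings
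\[
R_w=\F[x_1^{\pm1},\dots,x_n^{\pm1}]^{W_\sP}\supset R_w^0=\F[x_1^{\pm1},\dots,x_n^{\pm1}]^{S_n}.
\]
Let $\n\subset R_w$ be the maximal ideal at which the variables of the $i$-th block equal $\alpha_i$, and put $\n^0=\n\cap R_w^0$.

The elements of $R_w$ define compatible Hecke operators of levels $\sP_1$ and $\sP$, which commute with $\mathsf D_w$. Indeed, in characteristic $0$ the invariants under the pro-unipotent radical of $\sP$ can be computed in the Jacquet module for the Levi subgroup $\prod GL_{n_i}$, where $W_\sP$-invariant polynomials are central. These polynomials therefore preserve invariants under $\sP_1$ and $\sP$. Applying this to the compact induction of the trivial representation with integral coefficients gives integral Hecke operators.

\begin{lemma}\label{parahoric}
Let $K'$ be a neat level which is hyperspecial at $w$, and let $K''\subset K'$ be obtained by imposing level $\sP$. For all $i$, the trace map induces an isomorphism $H^i(K'')_\n\cong H^i(K')_{\n^0}$.
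\end{lemma}

\begin{proof}
Identities between Hecke operators can be checked on the invariants in smooth $\F$-representations. Since $q_w=1$ in $\F$, the Iwahori--Hecke algebra is $\F[x_i^{\pm1}]\rtimes S_n$, and the trace map acts on $\sP$-invariants as $\sum_{u\in S_n/W_\sP}u$. Choose $f\in R_w$ equal to $1$ at $\n$, and to $0$ at the other maximal ideals above $\n^0$. Write
\[
\Phi(X)=\prod_{1\ne u\in S_n/W_\sP}(X-uf)=\sum_ac_aX^a\in R_w[X].
\]
If $\res$ denotes pullback, we get
\[
\sum_ac_a\circ\res\circ\tr\circ f^a=\Phi(f)\notin\n,\qquad\tr\circ f^b\circ\res=\sum_u(uf)^b\notin\n^0\quad(b\ge1).
\]
For $b$ large, $f^b\circ\res$ maps $H^i(K')_{\n^0}$ into $H^i(K'')_\n$, so the second identity gives surjectivity. By Hensel's lemma, $R_w^0$ and $R_w$ have the same completion at $\n^0$ and $\n$. The kernel of the trace on $H^i(K'')_\n$ is thus an $R_w$-submodule, and it vanishes by the first identity.
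\end{proof}

Now let $Q$ be a finite set of such places, with distinct residue characteristics. Let $K_1(Q)\subset K_0(Q)\subset K$ be given by $\sP_1$ and $\sP$ at all $w\in Q$, and put $\mathsf D=\prod_w\mathsf D_w$. Let $M(Q)$ be the $\F$-linear dual of the localization of $\Pi^{K_1(Q)}$ at all the ideals $\n$. Put $b_0=\dim H^{i_0}(K)$, and fix $b_1\ge\max(b_0,\dim H^{i_0+1}(K))$.

\begin{lemma}\label{presentation}
The $\F[\mathsf D]$-module $M(Q)$ is minimally generated by $b_0$ elements, with at most $b_1$ relations.
\end{lemma}

\begin{proof}
As $i_0$ is the lowest degree, the Hochschild--Serre spectral sequence gives
\[
H^0(\mathsf D,\Pi^{K_1(Q)})=H^{i_0}(K_0(Q)),\qquad H^1(\mathsf D,\Pi^{K_1(Q)})\hookrightarrow H^{i_0+1}(K_0(Q)),
\]
compatibly with the rings $R_w$. Localize, and apply Lemma~\ref{parahoric} at each $w\in Q$. By Proposition~\ref{determinant} for the empty set, $H^{i_0}(K)$ is equal to its localization at each $\n^0$. Thus $H_0(\mathsf D,M(Q))$ has dimension $b_0$, and $H_1(\mathsf D,M(Q))$ has dimension at most $b_1$.
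\end{proof}

\subsection{Patching}

Let $\sG_1=\rho(G_{F(\zeta_\ell)})$. For an $\ell'$-element $h\in\sG_1$, the unit group $k[h]^\times$ of the subalgebra of $M_n(k)$ generated by $h$ is a torus. Let $H\subset GL_n(k)$ be the subgroup generated by all these tori.

\begin{prop}\label{patched}
Let $g\in G_{F_\Sigma}$, and put $q=\omega(g)$. There is a tuple of partitions $\lambda=(\lambda_\tau)$ with $r(\lambda)\ge j$ such that $\rho(g^\tau)H\subset Z_{\lambda_\tau,q}$ for all $\tau\in\Sigma$.
\end{prop}

\begin{proof}
\emph{Step 1: the deformation.} Put $c=\binom{b_1}{b_0}$. Every $\ell'$-element $h\in\sG_1$ lies in $\rho(G_{F(\zeta_{\ell^N})})$, for all $N$. We can therefore choose sets $Q_N$ which contain, for each such $h$, exactly $c+1$ places $w$ with $q_w\equiv1\bmod\ell^N$ and $\rho(\Frob_w)=h$. We index all $Q_N$ by one set. The group algebras $\F[\mathsf D]$ are then quotients of one power series ring
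\[
\Lambda=\F[[y_{w,i}]],
\]
where $1+y_{w,i}$ maps to the $i$-th generator of $\mathsf D_w$. By Lemma~\ref{presentation}, $M(Q_N)$ is the cokernel, over $\F[\mathsf D]$, of a $b_0\times b_1$ matrix with entries in the maximal ideal $\m_\Lambda$. Let $\T_N\subset\End(M(Q_N))$ be generated by $\Lambda$, the $R_w$ and the $T_{i,v}$. It is a local ring with residue field $\F$, and it carries a determinant $D_N$ by Proposition~\ref{determinant}.

Fix a nonprincipal ultrafilter on the integers $N$. As $\Lambda$ is compact, the matrices converge. Let $M\neq0$ be the cokernel of the limit. For each $a$, we have $M/\m_\Lambda^a=M(Q_N)/\m_\Lambda^a$ for all $N$ in some member of the ultrafilter. Taking limits of endomorphisms gives a homomorphism $\prod_N\T_N\to\End_\Lambda(M)$. Its image $\T_\infty$ is a finite local $\Lambda$-algebra with residue field $\F$. The support of $M$ is cut out by the $c$ maximal minors of the matrix. Hence $\T_\infty$ has a quotient $A$ which is a domain, with
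\[
\dim A\ge\dim\Lambda-c.
\]
Let $E$ be an algebraic closure of the fraction field of $A$. The $D_N$ define a determinant $D$ of the abstract group $\prod_NG_F$ with values in $A$. By \cite[Theorem 2.12]{Che14}, it comes from a semisimple representation $\rho_E$ over $E$. Its characteristic polynomials factor through the ultrapower $\Gamma$ of $G_F$, and hence so does $\rho_E$. Both $\rho$ and $\omega$ extend to $\Gamma$, and $D$ reduces to the determinant of $\rho$. Let $H_E$ be the identity component of the Zariski closure of $\rho_E(\Gamma)$.

\emph{Step 2: tori in $H_E$.} Fix $h$. For at least one of the $c+1$ indices $w$ belonging to $h$, the elements $1+y_{w,i}\in A^\times$ are multiplicatively independent. Otherwise, $c+1$ nonzero power series in disjoint sets of variables would vanish in $A$, contradicting the bound on $\dim A$. Fix this $w$. Let $\phi\in\Gamma$ be given by Frobenius lifts corresponding to $\varpi_w$. Let $\iota\in\Gamma$ be given by elements of inertia which map to $1\in\Z/\ell^N$.

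Let $P_i\in A[X]$ be the monic polynomial whose roots are the variables $x_a$ of the $i$-th block. It reduces to $(X-\alpha_i)^{n_i}$. The $P_i$ are thus pairwise comaximal, and there are $E_i\in A[X]$ with $E_i\equiv\delta_{ii'}\bmod P_{i'}$. We claim that
\begin{equation}\label{torus}
\sum_iz_iE_i(\rho_E(\phi))\in H_E\qquad\text{for all }z_1,\dots,z_s\in E^\times.
\end{equation}

Let $H'$ be the Zariski closure of the group generated by $\rho_E(\phi)$ and $\rho_E(\iota)$. By Proposition~\ref{determinant}~(2) and Brauer--Nesbitt, $H'$ is upper triangular in some basis. Moreover, wherever the diagonal of $\rho_E(\phi)$ carries a root of $P_i$, the diagonal of $\rho_E(\iota)$ carries $1+y_{w,i}$. By independence, the image of $H'$ in the diagonal torus contains the torus of all matrices which carry an arbitrary $z_i$ in these positions. Let $\phi_s\in H'$ be the semisimple part of $\rho_E(\phi)$. The identity component of its centralizer in $H'$ maps onto the identity component of the diagonal image, \cite[Proposition 9.6]{Bor91}, and so does a maximal torus $T'$ of this centralizer. The elements of $T'$ and $\phi_s$ commute and are semisimple, so they are simultaneously conjugate to their diagonal parts. Since $E_i(\rho_E(\phi))=E_i(\phi_s)$, this proves \eqref{torus}.

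\emph{Step 3: the relations on $H_E$.} Let $\Gamma_1$ be the ultrapower of $G_{F_\Sigma(\zeta_\ell)}$. Let $\mathbf H$ be the identity component of the Zariski closure of
\[
\{(\rho_E(\gamma^\tau))_\tau\mid\gamma\in\Gamma_1\}\subset GL_n(E)^\Sigma.
\]
Each map $\gamma\mapsto\gamma^\tau$ has image of finite index in $\Gamma$, so each projection maps $\mathbf H$ onto $H_E$. The ideal in Proposition~\ref{determinant}~(3) does not depend on $N$. Hence $J_{q^{-1},j}$ vanishes on the image of $g\Gamma_1$, and therefore on the coset $(\rho_E(g^\tau))_\tau\mathbf H$. This coset is irreducible. By Lemma~\ref{zeros}, it lies in a single $\prod_\tau Z_{\lambda_\tau,q}$ with $r(\lambda)\ge j$. Thus $\rho_E(g^\tau)H_E\subset Z_{\lambda_\tau,q}$ for all $\tau$.

\emph{Step 4: specialization.} Let $h_1,\dots,h_t$ be $\ell'$-elements of $\sG_1$, with $\phi_a$ and $E_{a,i}$ as in Step 2. With indeterminates $z_{a,i}$, form the polynomial
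\[
D\Big(X-g^\tau\prod_{a=1}^t\sum_iz_{a,i}E_{a,i}(\phi_a)\Big)\in A[z_{a,i}][X].
\]
By \eqref{torus} and Step 3, its coefficients satisfy the equations of $Z_{\lambda_\tau,q}$ for all values $z_{a,i}\in E^\times$, and hence identically. Now reduce modulo the maximal ideal of $A$. Then $E_{a,i}(\phi_a)$ becomes the projector onto the $i$-th eigenspace of $h_a$. We get $\rho(g^\tau)k[h_1]^\times\cdots k[h_t]^\times\subset Z_{\lambda_\tau,q}$, as claimed.
\end{proof}

\section{The Arthur type of a torsion class}\label{sec:final}

It remains to identify the group $H$, and to read off the Arthur type from Proposition~\ref{patched}.

\subsection{A lemma on finite groups}

\begin{lemma}\label{group}
Let $\sG\subset GL_n(k)$ be a finite group which is generated by $\ell'$-elements and acts semisimply, and let $\cA\subset M_n(k)$ be its linear span. Then the tori $k[h]^\times$, for $\ell'$-elements $h\in\sG$, generate $\cA^\times$.
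\end{lemma}

\begin{proof}
We have $\cA=\prod_\sigma\End(\sigma)$, where $\sigma$ runs over the distinct irreducible constituents. The group $H$ generated by the tori is closed and connected, \cite[Proposition 2.2]{Bor91}, and contains $\sG$. So it acts irreducibly on each $\sigma$, and is reductive. Let $T\subset H$ be a maximal torus.

Let $N\subset\sG$ be an $\ell'$-subgroup, with span $\cA_N$. The tori $k[h]^\times$ for $h\in N$ generate a closed subgroup of $\cA_N^\times$ whose Lie algebra contains $N$. This subgroup is therefore $\cA_N^\times$. Each idempotent $\epsilon$ of the group algebra of $N$ thus gives a cocharacter $z\mapsto z\epsilon+1-\epsilon$ of $H$. Its determinant on $\sigma$ has degree $\dim\epsilon\sigma=\dim\Hom_\sG(k[\sG]\epsilon,\sigma)$. By Brauer induction, \cite[\S17.2, Theorem 39]{Ser77}, the Grothendieck group of projective $k[\sG]$-modules is generated by projectives induced from elementary subgroups. An elementary group is the product of an $\ell$-group and an $\ell'$-group, so the modules $k[\sG]\epsilon$ already generate. In particular, they generate the projective cover of each $\sigma$. Therefore
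\[
(\det\nolimits_\sigma)_\sigma:X_\ast(T)\to\prod_\sigma\Z
\]
is surjective.

It follows that the connected centre of $H$ is all of $Z=\prod_\sigma\mathbb G_m$, and that $\pi_1(H/Z)$ maps onto $\prod_\sigma\Z/(\dim\sigma)$. Let $m_a-1$ be the ranks of the simple factors of $H$. The fundamental group of a simple adjoint group of rank $m-1$ has order at most $m$, with equality only in type $A$. Thus $\prod_\sigma\dim\sigma\le\prod_am_a$. On the other hand, each $\sigma$ is a tensor product of irreducible representations of the simple factors. Each factor acts nontrivially in some $\sigma$, and its nontrivial representations have dimension at least $m_a$. So equality holds throughout. Each simple factor is of type $A$, and acts nontrivially in exactly one $\sigma$, where it acts through the full special linear group of a tensor factor.

We must finally exclude that $H$ acts on some $\sigma=\sigma'\otimes\sigma''$ through $GL(\sigma')\otimes GL(\sigma'')$, with both factors of dimension greater than $1$. Suppose it does. Let $h$ be an $\ell'$-element, acting as $h'\otimes h''$. For almost all $z\in k$, we have $h+z\in H$, so $h'\otimes h''+z$ is a pure tensor. Hence $h'$ or $h''$ is scalar. As $\sigma$ is irreducible, there are $\ell'$-elements $h_1$ and $h_2$ which act as $h'\otimes1$ and $1\otimes h''$, with $h'$ and $h''$ not scalar. Then $h'\otimes h''$ has order prime to $\ell$, so it is the image of the $\ell'$-part of $h_1h_2$. This is a contradiction.
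\end{proof}

\subsection{Segments}

\begin{lemma}\label{segments}
A semisimple representation $\rho$ has a decomposition of largest type. Moreover, if $\lambda\le\lambda'$, then $r_a(\lambda)\le r_a(\lambda')$ for all $a$.
\end{lemma}

\begin{proof}
Unions of partitions respect the dominance order. We may therefore assume that all constituents of $\rho$ are twists of one $\sigma$, which has $e$ distinct twists. The multiplicities form a function $\nu$ on $\Z/e$, and a decomposition writes $\nu$ as a sum of images of intervals in $\Z$. Suppose that, after translation by multiples of $e$, two of the intervals are not nested and have an interval as their union. Replacing them by their union and intersection increases the type. So it suffices to consider \emph{reduced} decompositions, where this is impossible.

If $\nu$ has a zero, there is only one reduced decomposition. It consists of the maximal intervals in the sets $\{\nu\ge s\}$, for $s\ge1$. In general, let $[a,b]$ be a longest interval in a reduced decomposition. No other interval contains $a-1$ or $b+1$ modulo $e$. It follows that $m=\min\nu$ equals $\lfloor(b-a+1)/e\rfloor$, and that shortening $[a,b]$ by $me$ gives the reduced decomposition of $\nu-m$. The type is thus obtained from that of $\nu-m$ by adding $me$ to one part, possibly zero. Adding it to the largest part gives the type of a decomposition, and this type dominates all the others.

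For the second claim, we may assume that $\lambda'$ replaces two parts $x\ge y$ by $x+1$ and $y-1$. Take a maximizing tuple for $\lambda$, with entries $a_x$ and $a_y$ at these parts. Exchanging them if necessary, we may assume $a_x\ge a_y$. If $a_y<y$, the same tuple for $\lambda'$ gains $a_x-a_y$. If $a_y=y$, the entries $a_x+1$ and $a_y-1$ gain $x-a_x$.
\end{proof}

The same proof shows that for $g\in GL_n(k)$ there is a largest partition $\lambda$ with $g\in Z_{\lambda,q}$. We denote it by $\lambda_q(g)$.

\subsection{Conclusion}

Let $\sG_2\subset\sG_1=\rho(G_{F(\zeta_\ell)})$ be the subgroup generated by the $\ell'$-elements, and let $\cA$ be its span. It is normal in $\rho(G_F)$, so it acts semisimply, and $\sG_1/\sG_2$ is an $\ell$-group. Combining Proposition~\ref{patched} with Lemmas~\ref{group} and~\ref{segments}, we obtain the general form of our result.

\begin{thm}\label{master}
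Let $\m$ occur in $H^i(S_K,\F_\ell)$. For every $g\in G_{F_\Sigma}$ and all $(z_\tau)\in(\cA^\times)^\Sigma$,
\[
d-i\le\sum_{\tau\in\Sigma}r_{p_\tau}\big(\lambda_{\omega(g)}(\rho(g^\tau)z_\tau)\big).\eqno\Box
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{general}]
Poincar\'e duality replaces $i$ by $2d-i$, and $\rho$ by $\rho^\vee\omega^{1-n}$. This changes neither the hypotheses nor the partition $\lambda$. So it is enough to bound $d-i$. In each case, we will find $g$ and $z_\tau$ with $\lambda_{\omega(g)}(\rho(g^\tau)z_\tau)=\lambda$.

We will use Green's theorem, \cite[Theorem 8.11]{Nav98}. It says that an irreducible $k$-representation of $\sG_1$ restricts to a sum of distinct irreducible representations of $\sG_2$, whose number is a power of $\ell$, and that it is determined by any one of them.

For (1), take $g=1$, and $z_\tau\in\cA^\times$ general. Each constituent $\sigma$ of $\rho|_{\sG_2}$, of multiplicity $m$, contributes $\dim\sigma$ eigenvalues of multiplicity $m$. Hence $\lambda_1(z_\tau)=\lambda(\rho|_{\sG_2})$. This equals $\lambda(\rho|_{\sG_1})$ by Green's theorem.

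For (2), put $q=\omega(\Frob_v)$, which lies in $\omega(G_{F_\Sigma})$. Choose $g\in G_{F_\Sigma}$ of profinite order prime to $\ell$ with $\omega(g)=q$. Let $\sG=(\rho\oplus\omega)(G_F)$, and let $h\in\sG$ be the $\ell'$-part of the image of $\Frob_v$. In the preimage of $\langle q\rangle$ in $\sG/\sG_2$, both $h$ and $g^\tau$ generate complements to the normal $\ell$-subgroup $\sG_1/\sG_2$. By Schur--Zassenhaus, these complements are conjugate. As $\omega$ is injective on them, $h$ and $g^\tau$ are conjugate in $\sG/\sG_2$. So $\rho(g^\tau)z_\tau$ has the eigenvalues of $\rho(\Frob_v)$ for some $z_\tau\in\sG_2$.

For (3), restrict $\rho$ to $G_{F'}$, and put $e=[F(\zeta_\ell):F']$. Choose $g$ so that $q=\omega(g)$ has order $e$. Let $\sigma$ run over the constituents of $\rho$ up to twist by powers of $\omega$. Let $e_\sigma$ be the number of distinct twists of $\sigma$, and let $\nu_\sigma(s)$ be the multiplicity of $\sigma\omega^s$ in $\rho$. By Clifford theory, $\sigma|_{\sG_1}=\sigma_1\oplus\dots\oplus\sigma_t$ with $t=e/e_\sigma$. The summands are permuted cyclically by $g^\tau$, and they are distinct, also as $\sigma$ varies. They remain irreducible on $\sG_2$, by Green's theorem. Indeed, under the first hypothesis $\ell>n$. Under the second, $\sigma$ is isotypic on every normal subgroup, which also gives $t=1$. Thus $\cA=\prod_\sigma\prod_a\End(\sigma_a)$.

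As $z$ varies in $\cA^\times$, the action of $(\sigma(g^\tau)z)^t$ on $\sigma_1$ is arbitrary, independently for each $\sigma$. We can thus choose $z_\tau$ so that the eigenvalues of $\sigma(g^\tau)z_\tau$ are the elements of $\alpha_{\sigma,b}\,\mu_t$, for $1\le b\le\dim\sigma_1$, where all the $\alpha_{\sigma,b}$ lie in distinct cosets of $\langle q\rangle$. Since $\mu_t=\langle q^{e_\sigma}\rangle$, the multiplicity of $\alpha_{\sigma,b}\,q^s$ as an eigenvalue of $\rho(g^\tau)z_\tau$ is $\nu_\sigma(s)$. If $t=1$, or if $\nu_\sigma$ has a zero, then the largest type of $\nu_\sigma$ as a function on $\Z/e$ consists of $t$ copies of its largest type as a function on $\Z/e_\sigma$. When this holds for all $\sigma$, we get $\lambda_q(\rho(g^\tau)z_\tau)=\lambda(\rho)$.

In the remaining case, the first hypothesis holds, and some $\nu_\sigma$ has no zero. Then $n\ge e_\sigma\dim\sigma\ge e\ge n$, so $\rho=\sigma[e_\sigma]$. In that case $\lambda(\rho)=\lambda(\rho|_{\sG_1})$, and we conclude by (1).
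\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
As $\ell$ is unramified in $F$, it is unramified in $F_\Sigma$. Hence $\omega(G_{F_\Sigma})=\F_\ell^\times$, so $F'=F$ and $[F(\zeta_\ell):F]=\ell-1\ge n$. Now apply Theorem~\ref{general}~(3). The last assertion follows from $r(1^n)=0$.
\end{proof}

\end{document}
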